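\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\H{{\mathbb H}}
\def\sB{{\mathcal B}}
\def\sC{{\mathcal C}}
\def\sE{{\mathcal E}}
\def\sK{{\mathcal K}}
\def\sL{{\mathcal L}}
\def\sN{{\mathcal N}}
\def\sP{{\mathcal P}}
\def\sT{{\mathcal T}}
\def\sV{{\mathcal V}}
\def\sY{{\mathcal Y}}
\def\bG{{\bar G}}
\def\bg{{\bar g}}
\def\bd{{\bar d}}
\def\tY{{\tilde Y}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Aut}{Aut}

\title{The Prime Geodesic Theorem for Free Subgroups in All Dimensions, with Error Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M=\Gamma\backslash\H^n$ be a closed hyperbolic manifold and $F$ a free group of rank $r\ge2$. For $n=2,3$, Bowen described how the conjugacy classes of representations $F\to\Gamma$ are distributed in the character variety along telescoping paths. We prove an equidistribution theorem of this kind for every $n\ge 2$. It assumes only that the systole is large, and its error term is exponentially small in the systole.

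We also show that the number of conjugacy classes of convex cocompact free subgroups of rank $r$ carried by a graph of length at most $L$ is $P(L)e^{(n-1)L}+O(e^{(n-1-\kappa)L})$, where $P$ is a polynomial of degree $3r-4$ with an explicit leading coefficient. For $n=2$ there is a similar formula for immersed surfaces counted by boundary length.
\end{abstract}

\section{Introduction}

Fix a closed oriented hyperbolic manifold $M=\Gamma\backslash\H^n$. By the prime geodesic theorem ([Huber, 1959], [Margulis, 2004]), about $e^{(n-1)L}/((n-1)L)$ conjugacy classes of $\Gamma$ have translation length at most $L$. [Bowen, 2007] replaced elements of $\Gamma$ by representations of a free group, and showed that their conjugacy classes equidistribute in the character variety. His theorem requires $n=2$ or $3$, applies to paths of characters that are telescoping with respect to a pants decomposition, and has no error term. We remove the first two restrictions and supply an error term.

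The closest later results are leading order asymptotics in dimension 2. [Erlandsson and Souto, 2023] counted trivalent geodesic graphs with angles $2\pi/3$, and closed geodesics bounding a surface of given genus. [Wright, 2025] counted conjugacy classes of free subgroups by the length of a minimal carrier graph. In higher dimensions, [Chakraborty, Choi and Nag, 2026] found the order of growth for geodesics of given genus. We obtain the count of subgroups in every dimension, with all lower order powers of $L$ and a power saving remainder.

\subsection{Example 1: Pairs of Pants}

Let $n=2$. Consider the orientation preserving, locally isometric immersions into $M$ of a pair of pants with numbered geodesic boundary components, of lengths $l_1,l_2,l_3$. Our main result implies the following, for some $\kappa>0$ and all large $s$. If $L_1,L_2,L_3\ge s+1$ and $e^{-\kappa s}\le\delta\le1$, then the number of immersions with $|l_i-L_i|\le\delta$ for all $i$ is
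\begin{equation}\label{eqn:pants}
\frac{1+O(e^{-\kappa s}/\delta)}{\vol(T_1M)}\prod_{i=1}^3\int_{L_i-\delta}^{L_i+\delta}2\sinh(l/2)\,dl .
\end{equation}
For fixed $\delta$ the main term is the one in Bowen's first example.

\subsection{The Framework}\label{sec:framework}

Let $G=Isom^+(\H^n)=SO_0(n,1)$. Let $o\in\H^n$ be the point fixed by $K=SO(n)$, and put $|g|=d(o,go)$. Normalize Haar measure so that $\vol(\Gamma\backslash G)=\vol(M)$.

Let $F$ be free of rank $r\ge2$. Write $X(F,G)=Hom(F,G)/G$ and $X(F,\Gamma)=Hom(F,\Gamma)/\Gamma$, and let $\pi:X(F,\Gamma)\to X(F,G)$ be the natural map. The {\bf systole} of $[\rho]\in X(F,G)$ is
$$\sys[\rho]=\inf\{d(p,\rho(w)p):\ p\in\H^n,\ 1\ne w\in F\}.$$
We call $\rho$, and its image, {\bf Schottky} if the orbit map $F\to\H^n$ is a quasi-isometric embedding. Equivalently, $\rho$ is faithful and convex cocompact.

The Schottky representations form an open subset of $Hom(F,G)=G^r$ on which $G$ acts properly. So Haar measure on $G^r$ has a quotient $\mu$, characterized by
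$$\int_{G^r}f=\int\Big(\int_Gf(x^{-1}\rho x)\,dx\Big)d\mu[\rho]$$
for $f$ supported on this subset. Nielsen moves preserve Haar measure, so $\mu$ does not depend on the basis of $F$. The limiting measure will be
$$\nu=\vol(M)^{1-r}\mu .$$

We use graphs in place of pants decompositions. Let $Y$ be a connected trivalent graph of rank $r$, with vertex set $\sV$ and edge set $\sE$. Orient each edge. A {\bf labeling} is an element $g\in G^\sE$. Multiplying labels along paths defines its holonomy $\rho_g:\pi_1(Y)\to G$, up to conjugacy. A {\bf marking} is an isomorphism $m:F\to\pi_1(Y)$, up to conjugacy. The triple $(Y,m,g)$ is a {\bf carrier} of the character $[\rho_g\circ m]$. Define
$$\len(g)=\sum_{e\in\sE}|g_e|,\qquad \ell[\rho]=\inf\{\len(g):\ (Y,m,g)\text{ carries }[\rho]\}.$$
The {\bf excess} of a carrier of $[\rho]$ is $\ex(g)=\len(g)-\ell[\rho]$. If $H=\rho(F)$ is Schottky we also write $\ell(H)=\ell[\rho]$. It is the least length of a graph mapped to $H\backslash\H^n$ by a homotopy equivalence.

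Let $U_\epsilon=\{u\in G:\|u^{\pm1}-1\|<\epsilon\}$, where $\|\cdot\|$ is the operator norm. An {\bf $\epsilon$-perturbation} of a labeling $g$ is a labeling $g'$ with $g'_e\in U_\epsilon g_eU_\epsilon$ for all $e$. For $E\subset X(F,G)$, define $N_\epsilon E$ to be the set of characters carried by $\epsilon$-perturbations of carriers of elements of $E$ of excess less than $1$. This is an open set containing $E$. Put
$$\partial_\epsilon E=N_\epsilon E\setminus\{[\rho]\in E:\ N_\epsilon[\rho]\subset E\}.$$
In the situation of the next theorem, passing from $[\rho]$ to a point of $N_\epsilon[\rho]$ changes the translation length of any loop with boundedly many edges by $O(\epsilon)$ (lemma \ref{lem:stable}).

\subsection{Statement of the Main Result}

\begin{thm}\label{thm:main}
Let $n\ge2$ and $r\ge2$. There are $\kappa,C,s_1>0$, depending only on $M$ and $r$, with the following property. Let $s\ge s_1$, let $\epsilon=e^{-\kappa s}$, and let $E$ be any Borel set of characters of systole at least $s$. Then $N_\epsilon E$ consists of Schottky characters, and
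$$|\pi^{-1}(E)|\le(1+C\epsilon)\,\nu(N_\epsilon E),\qquad \nu(E)\le(1+C\epsilon)\,|\pi^{-1}(N_\epsilon E)|.$$
\end{thm}

\begin{cor}\label{cor:main}
If in addition $\nu(E)<\infty$, then
$$|\pi^{-1}(E)|=\nu(E)+O\big(\epsilon\,\nu(E)+\nu(\partial_\epsilon E)\big).$$
In particular, let $\{E_t\}$ be Borel sets of finite positive measure on which the infimum of the systole tends to infinity. If
$$\lim_{\epsilon\to0}\limsup_{t\to\infty}\frac{\nu(\partial_\epsilon E_t)}{\nu(E_t)}=0,$$
then $|\pi^{-1}(E_t)|\sim\nu(E_t)$.
\end{cor}

The next proposition identifies $\nu$ in low dimensions. It is a version of Witten's formula (see [Heusener and Porti, 2018]), and we prove it in order to fix the constant.

\begin{pro}\label{pro:FN}
Let $F=\pi_1(S)$ for a compact oriented surface $S$. Let $\sP$ be a pants decomposition of $S$, let $l_i$ be the boundary lengths, and let $dvol_\sP$ be Lebesgue measure in Fenchel-Nielsen coordinates. If $n=2$ then, on the Teichm\"uller space of $S$,
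$$d\nu=\vol(T_1M)^{1-r}\prod_i2\sinh(l_i/2)\,dvol_\sP.$$
If $n=3$ then, in local complex Fenchel-Nielsen coordinates,
$$d\nu=(2\pi\vol(T_1M))^{1-r}\prod_i|2\sinh(l_i/2)|^2\,dvol_\sP.$$
\end{pro}

{\bf Remark:} As the $l_i$ tend to infinity these become Bowen's densities, up to a constant factor. The arXiv version of his paper has $2^{-genus(S)}$ and $(2\pi)^{-r}$ where we find $1$ and $(2\pi)^{1-r}$. Example 2 gives an independent check of our constant for $n=2$.

{\bf Remark:} A hypothesis on the systole cannot be avoided, because the length spectrum of $M$ is discrete. Bowen derived the telescoping condition from large systole when $n=2$ and left the other dimensions open. We do not need that condition. Our regularity assumption on $E_t$ also differs from his. We allow windows that shrink exponentially in all directions. He keeps the length windows of fixed size but allows twist windows thinner than $e^{-\kappa s}$, and such sets are not covered by corollary \ref{cor:main}.

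\subsection{Counting Subgroups}

Now we drop the condition on the systole. Let $\sN_r(L)$ be the number of conjugacy classes of Schottky subgroups $H<\Gamma$ of rank $r$ with $\ell(H)\le L$. For $n\le3$ every free subgroup of finite rank is Schottky. When $n=3$ this follows from tameness and the covering theorem ([Calegari and Gabai, 2006], [Canary, 1996]).

Let $\Omega_k$ be the volume of the unit $k$-sphere, so that $\Omega_0=2$. Let $\sY$ contain one graph from each isomorphism class of connected trivalent graphs of rank $r$. Put $\mathfrak t_r=\sum_{Y\in\sY}|\Aut Y|^{-1}$, where automorphisms act on half-edges. For example $\mathfrak t_2=5/24$.

\begin{thm}\label{thm:subgroups}
For all $n\ge2$ and $r\ge2$ there are $\kappa>0$ and a polynomial $P$ of degree $3r-4$ such that
$$\sN_r(L)=P(L)e^{(n-1)L}+O(e^{(n-1-\kappa)L}).$$
The leading coefficient of $P$ is
$$\frac{\mathfrak t_r}{(n-1)\,(3r-4)!}\left(\frac{\Omega_{n-2}^2\,(27/32)^{n-1}}{\vol(T_1M)}\right)^{r-1}.$$
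\end{thm}

For $n=2$ the leading term is the count of Wright mentioned above, and the constant $\Omega_0^2\cdot 27/32=(3/2)^3$ appears in the work of Erlandsson and Souto. We do not compute the lower coefficients.

\subsection{The Dimension 2 Case}

Let $n=2$ and let $S$ be a compact connected oriented surface with nonempty boundary and Euler characteristic $1-r<0$. Let $\sN_S(L)$ be the number of conjugacy classes of subgroups of $\Gamma$ whose convex core is homeomorphic to $S$ and has total boundary length at most $L$. In other words, $\sN_S$ counts immersed copies of $S$ with geodesic boundary. Let $\mathfrak m_S$ be the sum of $|\Aut|^{-1}$ over the trivalent ribbon graphs whose thickening is $S$.

\begin{thm}\label{thm:surfaces}
There are $\kappa>0$ and a polynomial $P_S$ of degree $3r-4$ such that
$$\sN_S(L)=P_S(L)e^{L/2}+O(e^{(1/2-\kappa)L}).$$
The leading term of $P_S(L)$ is $\displaystyle\mathfrak m_S\Big(\frac2{\vol(T_1M)}\Big)^{r-1}\frac{(L/2)^{3r-4}}{(3r-4)!}$.
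\end{thm}

\subsubsection{Example 2: One Holed Tori}

Here $\mathfrak m_S=1/6$. So for some constants $c_1,c_2$ depending on $M$,
$$\sN_S(L)=\Big(\frac{L^2}{24\vol(T_1M)}+c_1L+c_2\Big)e^{L/2}+O(e^{(1/2-\kappa)L}).$$
The leading term agrees with the count in [Erlandsson and Souto, 2023, Theorem 1.2] of geodesics that bound an immersed torus. It is also what one gets by integrating the density of proposition \ref{pro:FN} over moduli space, whose orbifold volume at boundary length $b$ is $(b^2+4\pi^2)/48$.

\subsection{Proof Sketch}

As in the papers of Bowen and of Erlandsson and Souto, we count objects by measuring the set of their approximate realizations, and we estimate that measure by mixing, following Margulis. The main task is to choose weights on carriers so that each character has total weight exactly one and the weights vary slowly.

We weight the carriers of excess less than $1$. These develop to uniformly quasi-isometrically embedded trees, so any two of them differ by a change of graph of bounded complexity. From this we deduce that the weights are Lipschitz functions of the normalized matrices $g_e/\|g_e\|$. So they are stable under perturbation, and they converge exponentially fast when a single edge is stretched.

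For theorem \ref{thm:main}, large systole provides a spanning tree whose complementary edges are long, and we apply mixing to those edges only. For theorems \ref{thm:subgroups} and \ref{thm:surfaces} we split the contribution of every edge into a main term and a remainder. Multiplying out continues a generating series past its first pole.

\section{Notations and Conventions}

Put $h=n-1$. Constants may change from line to line. They depend only on $M$, $r$ and the parameters in the statement being proved.

Let $a_l$ be the translation by $l$ along a fixed geodesic through $o$. In the coordinates $g=ka_lk'$, Haar measure is $\Omega_{n-1}\sinh^h(l)\,dk\,dl\,dk'$, where $dk$ is a probability measure. The singular values of $g$ are $e^{|g|},1,\dots,1,e^{-|g|}$. Put $\bg=g/\|g\|$. Then $e^{-|g|}$ is the second singular value of $\bg$, so it is a $1$-Lipschitz function of $\bg$.

We identify $G$ with $\{\bg:g\in G\}$. Its closure in the space of matrices is the compact set $\bG=\{k\bar a_lk':0\le l\le\infty\}$, and $\|\bar a_l-\bar a_\infty\|=e^{-l}$. A point of $\partial G=K\bar a_\infty K$ corresponds to the pair $(\lim go,\lim g^{-1}o)\in S^{n-1}\times S^{n-1}$. Let $\lambda_\infty$ be the image of $dk\,dk'$ on $\partial G$. It is the uniform probability measure on $S^{n-1}\times S^{n-1}$.

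For labelings put $\bd(g,g')=\max_e\|\bg_e-\bg'_e\|$. The word Lipschitz refers to this metric. If $g'$ is an $\epsilon$-perturbation of $g$ with $\epsilon\le 1$, then $\bd(g,g')=O(\epsilon)$ and $\big||g'_e|-|g_e|\big|\le2\epsilon$.

A $1$-Lipschitz path $\phi$ in $\H^n$ is a {\bf $q$-quasi-geodesic} if $d(\phi(t),\phi(t'))\ge|t-t'|/q-q$ for all $t,t'$. We use three standard facts. For the first two see [Coornaert, Delzant and Papadopoulos, 1990, Chapter 3]. For the third see [Moore, 1987] or [Kleinbock and Margulis, 1996].
\begin{itemize}
\item {\bf Morse lemma.} A $q$-quasi-geodesic is at Hausdorff distance at most $C(q)$ from the geodesic with the same, possibly ideal, endpoints.
\item {\bf Local to global principle.} For each $q$ there are $T$ and $q'$ such that a path whose restrictions to intervals of length at most $T$ are $q$-quasi-geodesics is a $q'$-quasi-geodesic.
\item {\bf Exponential mixing.} There are $j_0$ and $\eta\in(0,1)$ such that for all smooth $f_1,f_2$ on $\Gamma\backslash G$ and all $g\in G$,
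$$\Big|\int f_1(y)f_2(yg)\,dy-\frac{\int f_1\int f_2}{\vol(M)}\Big|\le Ce^{-\eta|g|}\|f_1\|_{C^{j_0}}\|f_2\|_{C^{j_0}}.$$
\end{itemize}

\section{Counting Segments}

For $x,y\in\Gamma\backslash G$ let $\Lambda_{x,y}$ be the counting measure of $x^{-1}\Gamma y\subset G$. Since $M$ is compact, $\Lambda_{x,y}\{|g|\le l\}=O(e^{hl})$.

For $0<\epsilon\le1$ choose a smooth probability density $\psi$ supported in $U_\epsilon$ with $\|\psi\|_{C^{j_0}}=O(\epsilon^{-j_0-\dim G})$. For a function $f$ on $G$ put
$$f^\epsilon(g)=\iint f(u^{-1}gu')\psi(u)\psi(u')\,du\,du'.$$

\begin{lem}\label{lem:smooth}
There are functions $Q_{x,y}\ge0$ on $G$ with $\int f^\epsilon\,d\Lambda_{x,y}=\int f\,Q_{x,y}\,dg$. They satisfy $\int Q_{x,y}(g)\,dx=\int Q_{x,y}(g)\,dy=1$ and, with $\alpha=2(j_0+\dim G)$,
$$Q_{x,y}(g)=\vol(M)^{-1}\big(1+O(\epsilon^{-\alpha}e^{-\eta|g|})\big).$$
\end{lem}

\begin{proof}
Let $\Psi_x(y)=\sum_{\gamma\in\Gamma}\psi(x^{-1}\gamma y)$. Its integral over $\Gamma\backslash G$ in either variable is $1$. In the sum defining $\int f^\epsilon d\Lambda_{x,y}$, substitute $u'=y^{-1}\gamma^{-1}xug$. This gives the first formula, with
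$$Q_{x,y}(g)=\int_G\psi(u)\Psi_y(xug)\,du=\int_{\Gamma\backslash G}\Psi_x(y')\Psi_y(y'g)\,dy'.$$
The two integral identities follow, and the estimate is exponential mixing.
\end{proof}

The functions $\vartheta_j(l)=\max(0,1-|l-j|)$, $j=0,1,\dots$, sum to $1$ on $[0,\infty)$. Let $c_0=2^{-h}\Omega_{n-1}/\vol(M)$. For complex $z$ with $|\Re z-h|\le1$, define measures on $\bG$ by
$$\lambda_j(f)=\int\vartheta_j(|g|)e^{-z|g|}f(\bg)\,d\Lambda_{x,y}(g),\qquad \lambda'_j=\lambda_j-w_j\lambda_\infty,$$
where $w_j=c_0\int_0^\infty\vartheta_j(l)e^{(h-z)l}dl$. Below, $\|f\|_{Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{lem}\label{lem:edge}
The total variation of $\lambda'_j$ is $O(e^{(h-\Re z)j})$. With $\eta_1=\eta/(\alpha+1)$, and uniformly in $x$ and $y$,
$$|\lambda'_j(f)|\le C(1+|z|)\|f\|_{Lip}\,e^{(h-\Re z-\eta_1)j}.$$
\end{lem}

\begin{proof}
The first claim follows from the bound on $\Lambda_{x,y}$. For the second, assume $\|f\|_{Lip}=1$. Let $\Phi(g)=\vartheta_j(|g|)e^{-z|g|}f(\bg)$ and $\epsilon=e^{-\eta_1j}$.

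The function $\Phi^\epsilon-\Phi$ is supported in $\{|g|\le j+3\}$ and is $O(\epsilon(1+|z|)e^{-j\Re z})$. So we may replace $\Phi$ by $\Phi^\epsilon$. By lemma \ref{lem:smooth}, $\int\Phi^\epsilon d\Lambda_{x,y}$ equals $\vol(M)^{-1}\int\Phi\,dg$ up to $O(\epsilon e^{(h-\Re z)j})$. In polar coordinates $f(k\bar a_lk')=f(k\bar a_\infty k')+O(e^{-l})$ and $\sinh^h(l)=2^{-h}e^{hl}(1+O(e^{-l}))$. So $\vol(M)^{-1}\int\Phi\,dg=w_j\lambda_\infty(f)+O(e^{(h-\Re z-1)j})$.
\end{proof}

\section{Graphs and Free Subgroups: Definitions and Notation}

From now on all carriers use graphs from $\sY$. Each has $2r-2$ vertices and $3r-3$ edges. An edge $e$ runs from $e_-$ to $e_+$, and its reverse has label $g_e^{-1}$. For an edge path $c=e_1\cdots e_k$ put
$$g_c=g_{e_1}\cdots g_{e_k},\qquad \Pi_c(g)=\bg_{e_1}\cdots\bg_{e_k}.$$
Then $\log\|\Pi_c(g)\|=|g_c|-\sum_i|g_{e_i}|$. Inverses in $G$ are transposes conjugated by a fixed orthogonal matrix. So $\Pi_c$ is $k$-Lipschitz, whichever way the edges are traversed.

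Give the edge $e$ the length $1+|g_e|$, and lift this metric to the universal cover $\tY$. Fix a base vertex in $\tY$. The {\bf developing map} $\phi:\tY\to\H^n$ sends the endpoint of a path $c$ from the base vertex to $g_co$, and sends edges to geodesic segments at constant speed. It is $\rho_g$-equivariant and $1$-Lipschitz. An arc of length $t$ in one edge has an image of length at least $t-1$.

Every equivariant map that is geodesic on edges arises in this way, up to an isometry. Allowing graphs that are not trivalent does not lower $\ell[\rho]$. Indeed we may prune leaves, straighten at vertices of valence 2, and split other vertices by edges that are mapped to points.

The group $G^\sV$ acts on labelings by $(g\cdot x)_e=x_{e_-}^{-1}g_ex_{e_+}$. The carriers of $[\rho]$ on a given marked graph form one orbit, and we parametrize this orbit by $G^\sV$ with its Haar measure. Let $\sC[\rho]$ be the disjoint union of these measure spaces over all $(Y,m)$. Define a measure on $G^\sE$ by
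$$\Lambda_Y=\int_{(\Gamma\backslash G)^\sV}\ \bigotimes_{e\in\sE}\Lambda_{x_{e_-},x_{e_+}}\ dx.$$
It is concentrated on the set $\sL_Y=\Gamma^\sE\cdot G^\sV$.

\begin{lem}\label{lem:unfold}
Let $f=(f_{Y,m})$ be a nonnegative Borel function on carriers that vanishes unless the holonomy is Schottky. Let $I[\rho]=\int_{\sC[\rho]}f$. Then
$$\sum_{Y,m}\int f_{Y,m}\,dg=\int I\,d\mu,\qquad \sum_{Y,m}\int f_{Y,m}\,d\Lambda_Y=\sum_{[\rho]\in X(F,\Gamma)}I(\pi[\rho]).$$
If $f_{Y,m}=f_Y$ does not depend on $m$, then $I[\rho]=I(H)$ depends only on $H=\rho(F)$, and
$$\sum_Y\int f_Y\,d\Lambda_Y=\sum_{[H]}\frac{I(H)}{[\hat H:H]}.$$
The last sum is over conjugacy classes of Schottky subgroups of $\Gamma$ of rank $r$, and $\hat H$ is the normalizer of $H$ in $\Gamma$.
\end{lem}

\begin{proof}
Fix $Y$ and a spanning tree. There is a unique $x\in G^\sV$, trivial at the base vertex, that makes the labels on the tree trivial. This identifies $G^\sE$ with $G^{2r-3}\times G^r$, and the identification preserves Haar measure because $G$ is unimodular. The first formula now follows from the definition of $\mu$.

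In the same way $\Gamma^\sE/\Gamma^\sV=X(\pi_1(Y),\Gamma)$. A nonabelian subgroup of $\Gamma$ has trivial centralizer, so $\Gamma^\sV$ acts freely on the Schottky labelings in $\Gamma^\sE$. Unfolding gives
$$\int f_{Y,m}\,d\Lambda_Y=\sum_{[\gamma]\in X(\pi_1(Y),\Gamma)}\int_{G^\sV}f_{Y,m}(\gamma\cdot x)\,dx.$$
Summing over $(Y,m)$ gives the second formula.

For the third, fix an isomorphism $\rho:F\to H$. The map $m\mapsto[\rho\circ m^{-1}]$ is onto the classes with image conjugate to $H$. Its fibers have $[\hat H:H]$ elements, because $\hat H/H$ injects into $Out(H)$. This index is finite since $\hat H/H$ acts properly on the compact convex core of $H$.
\end{proof}

\section{Straight Carriers}

A labeling is {\bf $q$-straight} if its developing map sends every segment of $\tY$ to a $q$-quasi-geodesic. Its holonomy is then Schottky. We write $l(\cdot)$ for translation length.

\begin{lem}\label{lem:stable}
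For each $q$ there are $\epsilon_0>0$ and $q'$ with the following property. If $g$ is $q$-straight and $\bd(g,g')\le\epsilon_0$, then $g'$ is $q'$-straight. Moreover, for a cyclically reduced loop $c=e_1\cdots e_k$, the number $l(g_c)-\sum|g_{e_i}|$ is $O(k)$, and it differs from the corresponding number for $g'$ by at most $C(q,k)\bd(g,g')$.
\end{lem}

\begin{proof}
By the Morse lemma there is $D=D(q)$ such that
\begin{equation}\label{eqn:S}
|g_{cc'}|\ge|g_c|+|g_{c'}|-D,\qquad |g_c|\ge k/D-D
\end{equation}
whenever $cc'$ is reduced and $c$ has $k$ edges. In particular $\|\Pi_c(g)\|\ge e^{-Dk}$.

Conversely, suppose a labeling satisfies (\ref{eqn:S}) for paths with at most $k_0$ edges. Take a segment of length $t\le k_0-2$ that contains $k$ whole edges. Let $d_0$ be the distance between the images of its endpoints. Extend the segment to an edge path, apply (\ref{eqn:S}), and remove the added pieces by the triangle inequality. This gives $d_0\ge t-(D+1)(k+2)$ and $d_0\ge k/D-3D$. So the segment maps to a quasi-geodesic whose constant depends only on $D$. By the local to global principle, there is $k_0=k_0(D)$ for which the labeling must be straight, with a constant depending only on $D$.

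The first inequality in (\ref{eqn:S}) says $\|\Pi_{cc'}\|\ge e^{-D}\|\Pi_c\|\|\Pi_{c'}\|$. The second says that the ratio of the second to the first singular value of $\Pi_c$ is at most $e^{D-k/D}$. Since $\|\Pi_c(g)\|\ge e^{-Dk}$ and $\Pi_c$ is $k$-Lipschitz, both hold for $g'$, with $D+1$ in place of $D$, on paths with at most $k_0(D+1)$ edges, provided $\epsilon_0$ is small. This proves the first claim.

Finally, $\exp(l(g_c)-\sum|g_{e_i}|)$ is the top eigenvalue of $\Pi_c(g)$. Applying (\ref{eqn:S}) to powers of $c$ shows that it lies in $[e^{-Dk},1]$ and that $l(g_c)\ge1/D$. So all other eigenvalues are smaller in modulus by a factor of at least $e^{1/D}$. A simple, uniformly isolated eigenvalue is a Lipschitz function of the matrix.
\end{proof}

Statements close to the next lemma are known. See [Kapovich and Weidmann, 2003] for large systole, [Souto, 2008] for minimal carrier graphs in 3-manifolds, and [Kohav and Lazarovich, 2024] and [Lazarovich and Munro, 2026] for subgroups of hyperbolic groups. The proof uses the same two ideas, surgery and a gap in the edge lengths. We need a version for almost minimal carriers.

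\begin{lem}\label{lem:straight}
There are $s_0>0$ and $q$ such that every carrier of $[\rho]$ of excess at most $2$ is $q$-straight, provided that either
\begin{itemize}
\item[(i)] $\sys[\rho]\ge s_0$, or
\item[(ii)] $\rho$ is Schottky and conjugate into $\Gamma$.
\end{itemize}
\end{lem}

We call $[\rho]$ {\bf good} if it satisfies (i) or (ii).

\begin{proof}
Let $g$ be such a carrier. Suppose that the projection to $Y$ of a segment $[p,p']\subset\tY$ runs exactly once through an open arc $J$ of an edge, and meets $J$ nowhere else. We claim that
\begin{equation}\label{eqn:surgery}
length(J)\le d(\phi p,\phi p')+3.
\end{equation}
Attach to $Y$ a new edge joining the images of $p$ and $p'$. Then attach a disc along the loop formed by this edge and the projected segment. The resulting complex collapses to $Y$ across the new edge. It also collapses, across $J$, to the graph obtained by exchanging $J$ for the new edge. Sending the new edge to $[\phi p,\phi p']$ makes this graph a carrier of $[\rho]$. Its length is at least $\len(g)-2$, and (\ref{eqn:surgery}) follows.

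Now let $1\le a<T$, and suppose every edge is either {\it short}, of length at most $a$, or {\it long}, of length greater than $T$. In case (i) assume also that $s_0>3ra$. Let $\tY_0$ be a component of the union of the vertices and short edges of $\tY$, and let $Y_0$ be its image in $Y$.

The restriction of $\phi$ to $\tY_0$ is a quasi-isometric embedding with constants depending only on $a$. In case (i) this is because $Y_0$ is a tree of diameter at most $3ra$. In case (ii), write $g=\gamma\cdot x$ with $\gamma\in\Gamma^\sE$ and each $x_v$ in a fixed compact set. There are only finitely many possibilities for $Y_0$ and the restriction of $\gamma$ to it. Each one that occurs develops to a quasi-isometric embedding, since $\rho$ is Schottky and $\pi_1(Y_0)$ is undistorted in $F$.

Consider a segment $[p_1,p_2]\subset\tY$ of length at most $T$, and let $d_0=d(\phi p_1,\phi p_2)$. We will show that its length is at most $C(a)(d_0+1)$. This is clear if it lies in one edge. Otherwise it consists of an arc $J_1$ of a long edge, a segment in some $\tY_0$, and an arc $J_2$ of a long edge, any of which may be a point. Let $t_1\le t_2$ be the lengths of $J_1$ and $J_2$. By the previous paragraph it is enough to bound $t_2$.

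If the images of $J_1$ and $J_2$ in $Y$ have disjoint interiors, then $t_2\le d_0+3$ by (\ref{eqn:surgery}). If not, then since $t_1+t_2\le T$ they start along the same half-edge. So $wJ_1\subset J_2$ for some $w\ne1$ that stabilizes $\tY_0$, and we are in case (ii). Applying (\ref{eqn:surgery}) to $J_2\setminus wJ_1$ gives $t_2-t_1\le d_0+3$. Hence $\rho(w)$ moves $\phi p_1$ by at most $2d_0+3$.

An isometry of translation length $l$ moves a point at distance $R$ from its axis by at least $2\,\mathrm{arcsinh}(\cosh R\,\sinh(l/2))$. Here $l$ is at least the systole of $M$, so $\phi p_1$ is within $d_0+C$ of the axis of $\rho(w)$. By the Morse lemma this axis is within $C(a)$ of $\phi(\tY_0)$. Apply (\ref{eqn:surgery}) to a segment from $p_1$ to a suitable point of $\tY_0$. We get $t_1\le d_0+C(a)$, and therefore $t_2\le2d_0+C(a)$.

The constants just obtained do not depend on $T$. By the local to global principle there is $T(a)>a$ such that, if $T=T(a)$, then $g$ is straight with a constant depending only on $a$. Put $A_0=1$, $A_{j+1}=T(A_j)$ and $s_0=3rA_{3r-3}+1$. One of the $3r-2$ intervals $(A_j,A_{j+1}]$, $0\le j\le3r-3$, contains no edge length. Take $a=A_j$.
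\end{proof}

Next we compare two carriers of one character. Fix $Y$. For every $Y'\in\sY$ and every homotopy class of homotopy equivalences $Y'\to Y$, choose a representative $\tau$ as follows. The class identifies the ends of $\tY'$ with those of $\tY$, equivariantly. For each vertex $v'$ of $\tY'$ choose, equivariantly, three ends with center $v'$. Let $\tilde\tau(v')$ be the center of the same ends in $\tY$. Send edges to reduced, possibly constant, edge paths.

Let $\sT$ be the set of these maps. It contains every automorphism of $Y$, and it does not depend on any labeling. For $\tau\in\sT$ put $(\tau^*g)_{e'}=g_{\tau(e')}$. The map $(\tau,x)\mapsto(\tau^*g)\cdot x$ identifies $\sT\times G^{2r-2}$ with $\sC[\rho_g]$ as a measure space. Let $n_\tau(e)$ be the total number of times that the paths $\tau(e')$ traverse $e$, in either direction.

The following lemma is similar to a proposition of Erlandsson and Souto on graphs with long edges. Here we have to allow short edges.

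\begin{lem}\label{lem:transition}
For each $q$ there is $B$ such that if $g$ and $g'=(\tau^*g)\cdot x$ are both $q$-straight, then
\begin{enumerate}
\item $|x_{v'}|\le B$ for every vertex $v'$,
\item every path $\tau(e')$ has at most $B$ edges,
\item $n_\tau(e)=1$ whenever $|g_e|>B$.
\end{enumerate}
Consequently $\len(g')=\len(g)+O(1)$.
\end{lem}

\begin{proof}
Normalize the developing maps $\phi,\phi'$ to be equivariant for the same representation. Then $|x_{v'}|=d(\phi'v',\phi\tilde\tau v')$, and the two maps agree on ends. By the Morse lemma, $\phi'v'$ and $\phi\tilde\tau v'$ are both within $C$ of all three sides of one ideal triangle. So they are within $C$ of each other, which is (1). By the same argument, for each vertex $v$ of $\tY$ there is a vertex $v'$ of $\tY'$ with $d(\phi v,\phi'v')\le C$. Also, by (1) and the Morse lemma, $\phi(\tilde\tau e')$ lies within $C$ of $\phi'(e')$ for each edge $e'$ of $\tY'$.

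Let $v$ be a vertex on $\tilde\tau(e')$, and let $v'$ be as above. Then $\phi'v'$ is within $C$ of $\phi'(e')$, so $v'$ is within $C$ of $e'$. A path from a vertex to an edge reaches it at an endpoint, so $v'$ is within $C$ of an endpoint of $e'$. Hence $v$ is within $C$ of an endpoint of $\tilde\tau(e')$. Edges have length at least $1$, and (2) follows.

Let $p$ be the midpoint of a lift of $e$. Then $n_\tau(e)$ is the number of edges $e'$ of $\tY'$ with $p\in\tilde\tau(e')$. It is positive because the image of $\tilde\tau$ is an invariant subtree, hence all of $\tY$. Suppose there are two such edges. Each contains a point whose image is within $C$ of $\phi p$. These two points are within $C$ of each other, and there is a vertex $v'$ between them. So the vertex $\tilde\tau(v')$ is within $C$ of $p$, and $|g_e|$ is bounded. This proves (3).

By (1), (2) and (\ref{eqn:S}), $\len(g')=\sum_en_\tau(e)|g_e|+O(1)$. The last claim follows from (2) and (3).
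\end{proof}

\section{A Partition of Unity}

Let $\theta(t)=\max(0,1-t)$. For good $[\rho]$, and for labelings $g$ with good holonomy, define
$$Z[\rho]=\int_{\sC[\rho]}\theta(\ex),\qquad\chi(g)=\frac{\theta(\ex(g))}{Z[\rho_g]}.$$
Set $\chi=0$ on all other labelings. These functions do not depend on markings.

\begin{lem}\label{lem:partition}
If $[\rho]$ is good, then the set $\{\ex\le2\}\subset\sC[\rho]$ has measure at most $C$, and $1/C\le Z[\rho]\le C$. In particular $\chi$ is bounded and $\int_{\sC[\rho]}\chi=1$.

There is $\epsilon_1>0$ with the following property. Suppose $g$ and $g'$ have good holonomy, $\ex(g)\le1$, and $\epsilon=\bd(g,g')\le\epsilon_1$. Then
$$|\ex(g)-\ex(g')|\le C\epsilon,\qquad|\chi(g)-\chi(g')|\le C\epsilon.$$
\end{lem}

\begin{proof}
The upper bounds follow from lemma \ref{lem:straight} and parts (1) and (2) of lemma \ref{lem:transition}. For the lower bound, take a carrier of excess less than $1/4$. Acting on it by any $x$ with all $|x_v|\le1/(24r)$ keeps the excess below $1/2$.

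Now let $g,g'$ be as stated. By lemmas \ref{lem:stable} and \ref{lem:straight} there is one constant $q$ such that $g$, $g'$, and all carriers of their characters of excess at most $2$ are $q$-straight. Define
\begin{align*}
\Delta_g(\tau,x)&=\len((\tau^*g)\cdot x)-\len(g)\\
&=\sum_{e'}\log\big\|x_{e'_-}^{-1}\,\Pi_{\tau(e')}(g)\,x_{e'_+}\big\|+\sum_e(n_\tau(e)-1)|g_e|.
\end{align*}
Let $\sK$ be the set of $(\tau,x)$ for which $(\tau^*g)\cdot x$ or $(\tau^*g')\cdot x$ has excess at most $2$. It has bounded measure.

We claim that $|\Delta_g-\Delta_{g'}|\le C\epsilon$ on $\sK$. By lemma \ref{lem:transition}, the $x_{v'}$ and the number of edges in each $\tau(e')$ are bounded. So by (\ref{eqn:S}) the norms in the first sum are bounded below, and that sum changes by $O(\epsilon)$. In the second sum, a term with $n_\tau(e)\ne1$ has $|g_e|\le B$ or $|g'_e|\le B$. Since $|e^{-|g_e|}-e^{-|g'_e|}|\le\epsilon$, such a term also changes by $O(\epsilon)$ when $\epsilon_1$ is small. This proves the claim.

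Finally,
$$\ex(g)=-\inf_\sK\Delta_g,\qquad Z[\rho_g]=\int_\sK\theta\big(\Delta_g+\ex(g)\big),$$
and the same formulas hold for $g'$. The two estimates follow.
\end{proof}

\begin{cor}\label{cor:lip}
The function $\chi$ is Lipschitz on $\sL_Y$, and $\ex$ is Lipschitz on $\sL_Y\cap\{\chi>0\}$.
\end{cor}

\begin{proof}
Let $g,g'\in\sL_Y$ be close, with $\chi(g)>0$. By lemmas \ref{lem:straight} and \ref{lem:stable}, $g'$ is straight, so its holonomy is good, and lemma \ref{lem:partition} applies. For pairs that are not close, use the fact that both functions are bounded.
\end{proof}

A real Lipschitz function on a subset of a metric space extends to a Lipschitz function on the whole space. So the two restrictions in corollary \ref{cor:lip} extend to Lipschitz functions $\hat\chi\ge0$ and $\widehat\ex$ on $\bG^\sE$.

\section{Stretching the Edges}

\begin{pro}\label{pro:count}
Let $f\ge0$ and $\beta$ be real Lipschitz functions on $\bG^\sE$, and let
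$$\sN(L)=\int_{\{\len(g)-\beta(\bg)\le L\}}f(\bg)\,d\Lambda_Y(g).$$
Then $\sN(L)=P(L)e^{hL}+O(e^{(h-\kappa)L})$, where $\kappa>0$ and $P$ is a polynomial of degree at most $3r-4$. The coefficient of $L^{3r-4}$ is
$$\frac{(\vol(M)^2c_0^3)^{r-1}}{h\,(3r-4)!}\int_{(\partial G)^\sE}fe^{h\beta}\,d\lambda_\infty^{\otimes\sE}.$$
\end{pro}

\begin{proof}
Let $f_z=fe^{z\beta}$. For $|\Re z-h|\le1$ we have $\|f_z\|_{Lip}=O(1+|z|)$. For $h<\Re z\le h+1$,
$$\zeta(z):=\int e^{-zL}d\sN(L)=\int_{(\Gamma\backslash G)^\sV}\Big(\bigotimes_{e}\sum_{j\ge0}\lambda_{e,j}\Big)(f_z)\,dx.$$
Here $\lambda_{e,j}$ is the measure $\lambda_j$ of lemma \ref{lem:edge} for the pair $(x_{e_-},x_{e_+})$, and everything converges absolutely. Write $\lambda_{e,j}=w_j\lambda_\infty+\lambda'_{e,j}$ and use $\sum_jw_j=c_0/(z-h)$. Multiplying out gives
$$\zeta(z)=\sum_{\sE'\subset\sE}\Big(\frac{c_0}{z-h}\Big)^{|\sE\setminus\sE'|}R_{\sE'}(z),$$
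where
$$R_{\sE'}(z)=\sum_{(j_e)_{e\in\sE'}}\int\Big(\bigotimes_{e\in\sE'}\lambda'_{e,j_e}\otimes\bigotimes_{e\notin\sE'}\lambda_\infty\Big)(f_z)\,dx.$$

Each summand of $R_{\sE'}$ is holomorphic in $z$. To bound it, use the Lipschitz estimate of lemma \ref{lem:edge} for an edge with the largest $j_e$, and the total variation estimate for the other edges. The result is
$$C(1+|z|)^2\exp\Big((h-\Re z)\sum_ej_e-\eta_1\max_ej_e\Big).$$
Let $\kappa_0=\eta_1/(6r)$. For $h-\kappa_0\le\Re z\le h+1$ the exponent is at most $-\frac12\eta_1\max_e j_e$. So $R_{\sE'}$ is holomorphic and $O((1+|z|)^2)$ in this strip. Thus $\zeta$ continues to the strip, with no pole except at $h$. That pole has order at most $3r-3$, and only $\sE'=\emptyset$ contributes to this order.

Define $P$ by $P(L)e^{hL}=\mathrm{Res}_{z=h}\,\zeta(z)e^{zL}/z$. Since $R_\emptyset(h)=\vol(M)^{2r-2}\lambda_\infty^{\otimes\sE}(f_h)$, the coefficient of $L^{3r-4}$ is as stated.

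Let $\varphi$ be a smooth probability density on $[-1,1]$, and let $\hat\varphi(z)=\int\varphi(t)e^{zt}dt$. For $0<\delta\le1$,
$$\sN_\delta(L):=\int\sN(L+\delta t)\varphi(t)\,dt=\frac1{2\pi i}\int_{\Re z=h+1}\zeta(z)\hat\varphi(\delta z)e^{zL}\frac{dz}z.$$
In the strip $\hat\varphi(\delta z)=O((\delta|z|)^{-3})$, and near $z=h$ we have $\hat\varphi(\delta z)=1+O(\delta)$. Moving the contour to $\Re z=h-\kappa_0$ gives
$$\sN_\delta(L)=P(L)e^{hL}+O(\delta L^{3r}e^{hL})+O(\delta^{-3}e^{(h-\kappa_0)L}).$$
Since $\sN$ is nondecreasing, $\sN_\delta(L-\delta)\le\sN(L)\le\sN_\delta(L+\delta)$. Take $\delta=e^{-\kappa_0L/4}$ and $\kappa=\kappa_0/5$.
\end{proof}

To find leading coefficients we need the values of $\hat\chi$ on $(\partial G)^\sE$. A point of this set assigns a point of $S^{n-1}$ to each half-edge, hence a triple $\xi_v\in(S^{n-1})^3$ to each vertex $v$. Under $\lambda_\infty^{\otimes\sE}$ all these points are independent and uniform.

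For a triple $\xi=(\xi^1,\xi^2,\xi^3)$ of distinct points, let $\sB_\xi$ be the sum of their Busemann functions, normalized to vanish at $o$. It is proper and strictly convex. Its minimum is at the center $p(\xi)$ of the ideal triangle, where the three directions meet at angles $2\pi/3$. Put $\ex(\xi)=-\min\sB_\xi$. Fix a triple $\xi_0$ centered at $o$, and put
$$Z_0=\int_{(\H^n)^\sV}\theta\Big(\sum_v\sB_{\xi_0}(p_v)\Big)\,dp.$$

\begin{lem}\label{lem:limit}
Every point of $(\partial G)^\sE$ is the limit of a sequence $g^i\in\sL_Y$. Suppose each of its triples $\xi_v$ consists of distinct points. Then $g^i$ has good holonomy for large $i$, and
$$\ex(g^i)\to\sum_v\ex(\xi_v),\qquad Z[\rho_{g^i}]\to|\Aut Y|\,Z_0.$$
\end{lem}

\begin{proof}
By lemma \ref{lem:edge} with $z=h$, we have $\lambda_j(f)\to c_0\lambda_\infty(f)$ for every Lipschitz $f$. So $x^{-1}\Gamma y$ accumulates at every point of $\partial G$. This proves the first claim.

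The edge lengths of $g^i$ tend to infinity, and the angles at the vertices of its developed tree are bounded below. By the local to global principle the $g^i$ are uniformly straight for large $i$, so their holonomy is good.

Suppose $(\tau^*g^i)\cdot x$ has excess at most $2$. By lemmas \ref{lem:straight} and \ref{lem:transition}, $x$ lies in a fixed compact set, and for large $i$ we have $n_\tau(e)=1$ for all $e$. We claim that $\tau$ is then an automorphism of $Y$. Exactly three germs of arcs leave the preimage of a vertex. Each component of this preimage is either an interior point of an edge, with two germs leaving it, or a tree with $j\ge1$ vertices, with $j+2$ germs leaving it. So the preimage is a single vertex, and the claim follows.

It remains to note that, uniformly for $x$ in compact sets,
$$\len(g^i\cdot x)-\len(g^i)\to\sum_v\sB_{\xi_v}(x_vo).$$
Taking infima gives the first limit. Integrating gives the second, because $\sB_\xi+\ex(\xi)$ is the composition of $\sB_{\xi_0}$ with an isometry.
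\end{proof}

\begin{lem}\label{lem:constant}
We have
$$(\vol(M)^2c_0^3)^{r-1}\int\hat\chi\,e^{h\,\widehat\ex}\,d\lambda_\infty^{\otimes\sE}=\frac1{|\Aut Y|}\left(\frac{\Omega_{n-2}^2(27/32)^{n-1}}{\vol(T_1M)}\right)^{r-1}.$$
If $n=2$, each of the $2^{2r-2}$ choices of cyclic orders for the triples $\xi_v$ contributes the same amount.
\end{lem}

\begin{proof}
Define a measure on triples by $d\omega=e^{h\ex(\xi)}d\xi^1d\xi^2d\xi^3$. Moving the base point from $o$ to $p$ multiplies $d\xi^1d\xi^2d\xi^3$ by $e^{-h\sB_\xi(p)}$ and adds $\sB_\xi(p)$ to $\ex(\xi)$. So $\omega$ is invariant under all isometries of $\H^n$. These act transitively on triples of distinct points, with compact stabilizers. Hence $\omega$ is the image of a Haar measure of the full isometry group under $x\mapsto x^{-1}\xi_0$.

Now $p(x^{-1}\xi_0)=x^{-1}o$ and $\ex(x^{-1}\xi_0)=\sB_{\xi_0}(xo)$. So there is a constant $\omega_0$ with
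$$p_*\omega=\omega_0\vol,\qquad \ex_*\omega=\omega_0\,(\sB_{\xi_0})_*\vol.$$
By lemma \ref{lem:limit}, the integral in the statement is therefore
$$\frac1{|\Aut Y|Z_0}\int\theta\Big(\sum_v\ex(\xi_v)\Big)\prod_vd\omega(\xi_v)=\frac{\omega_0^{2r-2}}{|\Aut Y|}.$$
When $n=2$, a reflection preserves $\omega$ and $\ex$ and reverses cyclic order. This proves the last claim.

We compute $\omega_0$ as the density of $p_*\omega$ at $o$. View the $\xi^i$ as unit vectors at $o$, so that $\nabla\sB_\xi(o)=-\sum\xi^i$. The conditions $p(\xi)=o$ and $\sum\xi^i=0$ define the same submanifold of triples, and $\ex=0$ on it. Along it, the differential of $\sum\xi^i$ is the differential of $p$ followed by the Hessian of $\sB_\xi$. This Hessian is $\sum_i(I-\xi^i\otimes\xi^i)$, with determinant $(3/2)^23^{n-2}=3^n/4$. By the coarea formula, $\omega_0$ is $3^n/4$ times the density at $0$ of a sum of three independent uniform unit vectors.

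That density equals the density of $\xi^1+\xi^2$ at a unit vector. The angle $t$ between $\xi^1$ and $\xi^2$ has density $\Omega_{n-2}\sin^{n-2}(t)/\Omega_{n-1}$, and $|\xi^1+\xi^2|=2\cos(t/2)$. Evaluating at $t=2\pi/3$ gives
$$\omega_0=\frac{3^n}4\cdot\frac{\Omega_{n-2}}{\Omega_{n-1}^2}\Big(\frac{\sqrt3}2\Big)^{n-3}.$$
Since $\vol(T_1M)=\Omega_{n-1}\vol(M)$, we get $\vol(M)^2c_0^3\omega_0^2=\Omega_{n-2}^2(27/32)^{n-1}/\vol(T_1M)$.
\end{proof}

\section{Surfaces with Boundary}

Let $n=2$ and let $g$ be a straight labeling. The boundary components of the convex core of $\rho_g$ are represented by cyclically reduced loops in $Y$, which we call the {\bf boundary loops}. Let $\ell_\partial(g)$ be the total boundary length of the core.

\begin{lem}\label{lem:boundary}
For each $q$ there are $B$ and $\epsilon_2>0$ such that the following hold for every $q$-straight $g$.
\begin{enumerate}
\item The boundary loops traverse each edge $e$ at most $B$ times in total, and exactly twice if $|g_e|>B$.
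\item If $\bd(g,g')\le\epsilon_2$, then $g$ and $g'$ are joined by a path of labelings with Schottky holonomy. So they have the same boundary loops and homeomorphic cores.
\end{enumerate}
Moreover $\len-\ell_\partial/2$ is bounded and Lipschitz on the set of $q$-straight labelings.
\end{lem}

\begin{proof}
A lift of $e$, with midpoint $p$, divides the ends of $\tY$, and hence the limit set, into two parts. The traversals of $e$ correspond to the sides of the convex hull of the limit set that have an endpoint in each part. By the Morse lemma these sides pass within $C$ of $\phi p$. They bound disjoint half-planes, so their number is bounded.

The rays from $\phi p$ to points of either part pass within $C$ of the corresponding endpoint of the developed edge. If $|g_e|$ is large, the two parts therefore lie in disjoint arcs of the circle, and exactly two sides join them. This proves (1).

When $n=2$, the map $(k,l,k')\mapsto k\bar a_lk'$ is injective for $0<l\le\infty$. So $\bG$ is a compact manifold with boundary, and its interior is $G$. Thus if $\epsilon_2$ is small, $g$ and $g'$ are joined by a path in $G^\sE$ that stays within $\epsilon_0$ of $g$. Lemma \ref{lem:stable} gives (2).

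Let $n_\partial(e)$ be the number of traversals of $e$. Summing over the boundary loops $c$,
$$\ell_\partial(g)-2\len(g)=\sum_c\Big(l(g_c)-\sum_{e\in c}|g_e|\Big)+\sum_e(n_\partial(e)-2)|g_e|.$$
The first sum is bounded and Lipschitz by (1), (2) and lemma \ref{lem:stable}. So is the second, because it involves only edges with $|g_e|\le B$.
\end{proof}

\begin{proof}[Proof of proposition \ref{pro:FN}]
The measure $\vol(\Gamma\backslash G)^{1-r}\mu$ does not depend on the normalization of Haar measure. In this proof we use the Riemannian volume of the frame bundle. Then $\vol(\Gamma\backslash G)$ is $\vol(T_1M)$ if $n=2$, and $2\pi\vol(T_1M)$ if $n=3$.

Let $n=2$, and write $\sigma_i=2\sinh(l_i/2)$. Let $a^\perp_y$ be the translation by $y$ along the geodesic through $o$ perpendicular to the axis of $a_t$. Computing $g^{-1}dg$ gives
\begin{align*}
dg&=\sinh(y)\,dy\,dt\,dt'&&\text{for }g=a_ta^\perp_ya_{t'},\\
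dg&=\sigma_2^2\sinh(y)\,dl_2\,dy\,dt&&\text{for }g=(a_ta^\perp_y)a_{l_2}(a_ta^\perp_y)^{-1}.
\end{align*}
In a pair of pants, the distance $y$ between the first two boundary curves satisfies
$$\cosh(l_3/2)=\sinh(l_1/2)\sinh(l_2/2)\cosh(y)-\cosh(l_1/2)\cosh(l_2/2).$$
So $\sinh(y)\,dy=\sigma_3\,dl_3/(\sigma_1\sigma_2)$ when $l_1$ and $l_2$ are fixed.

Build $S$ from an annulus by attaching pairs of pants one at a time, each along one or two boundary curves. Each step adds one free generator. Attaching along two curves, of lengths $l_1$ and $l_2$, multiplies the measure by $\frac{\sigma_3}{\sigma_1\sigma_2}dl_3\,dt\,dt'$. Attaching along one curve, of length $l_1$, multiplies it by $\frac{\sigma_2\sigma_3}{\sigma_1}dl_2\,dl_3\,dt$. Here $t$ and $t'$ are twist parameters. The annulus contributes $\sigma_1^2\,dl_1$, by the Weyl integration formula, and its centralizer $\{a_t\}$ absorbs one twist at the first step. So at every stage there is one factor $\sigma_i$ for each boundary curve. This proves the formula for one decomposition, and $dvol_\sP$ is the same for all of them by [Wolpert, 1985].

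Let $n=3$. Haar measure is the squared modulus of the holomorphic extension of the volume form of $PSL_2(\mathbb R)$. The identity of forms just proved holds on Teichm\"uller space, which is totally real and of full real dimension. By analytic continuation it holds, up to sign, wherever complex Fenchel-Nielsen coordinates are defined. Take squared moduli.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $q$ be as in lemma \ref{lem:straight}, and let $q'\ge1$ be as in lemma \ref{lem:stable}. Put $\kappa=\eta_1/(3rq')$. Take $s_1\ge q's_0$ so large that those lemmas and lemma \ref{lem:partition} apply to $\epsilon$-perturbations.

Let $g$ be a carrier of an element of $E$ with $\ex(g)<1$, and let $g'$ be an $\epsilon$-perturbation of $g$. Then $g'$ is $q'$-straight. For every cyclically reduced loop $c$,
$$l(g'_c)\ge\frac1{q'}\sum_{e\in c}(1+|g'_e|)\ge\frac1{q'}\sum_{e\in c}|g_e|\ge\frac s{q'}.$$
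So every character in $N_\epsilon E$ has systole at least $s/q'\ge s_0$. It is therefore good, and Schottky.

Define two functions on carriers by
$$f=\chi\cdot1_E,\qquad f_+=(\chi+C\epsilon\,1_{\{\ex\le2\}})\cdot1_{N_\epsilon E},$$
where $1_E$ and $1_{N_\epsilon E}$ are evaluated at the character carried. By lemma \ref{lem:partition}, if $C$ is large then $f(g)\le f_+(g')$ whenever $g'$ is an $\epsilon$-perturbation of $g$. This relation between $g$ and $g'$ is symmetric. So, applying the smoothing of lemma \ref{lem:smooth} in every edge,
\begin{equation}\label{eqn:sandwich}
f\le(f_+)^\epsilon,\qquad f^\epsilon\le f_+.
\end{equation}
By lemma \ref{lem:partition} again, the integrals of $f$ and $f_+$ over $\sC[\rho]$ are $1_E[\rho]$ and $(1+O(\epsilon))1_{N_\epsilon E}[\rho]$.

By lemma \ref{lem:smooth}, for any $\Phi\ge 0$ on $G^\sE$ we have $\int\Phi^\epsilon d\Lambda_Y=\int\Phi\,Q\,dg$, where
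$$Q(g)=\int_{(\Gamma\backslash G)^\sV}\prod_eQ_{x_{e_-},x_{e_+}}(g_e)\,dx.$$
Suppose $g$ carries a character in $N_\epsilon E$. Then every cycle of $Y$ contains an edge with $|g_e|\ge s/(3rq')$. So the edges shorter than this lie in a spanning tree. For each of the $r$ edges outside the tree, the factor in $Q(g)$ is $\vol(M)^{-1}(1+O(\epsilon))$, by lemma \ref{lem:smooth} and the choice of $\kappa$. Integrate the remaining factors one leaf at a time. Each contributes $1$, and the last vertex contributes $\vol(M)$. Hence
$$Q(g)=\vol(M)^{1-r}(1+O(\epsilon)).$$

Now apply lemma \ref{lem:unfold} and (\ref{eqn:sandwich}). With all sums taken over $(Y,m)$,
\begin{align*}
|\pi^{-1}(E)|&=\sum\int f\,d\Lambda_Y\le\sum\int f_+Q\,dg\le(1+C\epsilon)\,\nu(N_\epsilon E),\\
(1-C\epsilon)\,\nu(E)&\le\sum\int fQ\,dg\le\sum\int f_+\,d\Lambda_Y\le(1+C\epsilon)\,|\pi^{-1}(N_\epsilon E)|.\qedhere
\end{align*}
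\end{proof}

\begin{proof}[Proof of corollary \ref{cor:main} and formula (\ref{eqn:pants})]
The set $E\setminus\partial_\epsilon E$ is coanalytic, hence measurable. Choose a Borel subset $E'$ of it with the same measure. Then $N_\epsilon E'\subset E$. Apply the first inequality of theorem \ref{thm:main} to $E$ and the second to $E'$. This gives the estimate. The asymptotic formula follows because $\partial_\epsilon E$ increases with $\epsilon$.

For (\ref{eqn:pants}), let $E$ be the box $\{|l_i-L_i|\le\delta\}$ in the Teichm\"uller space of the pair of pants. On $E$ the systole is $\min l_i\ge s$. By lemmas \ref{lem:stable}, \ref{lem:straight} and \ref{lem:boundary}, each point of $N_\epsilon[\rho]$ lies in the same Teichm\"uller space as $[\rho]$, and its boundary lengths differ from those of $[\rho]$ by $O(\epsilon)$. So $\nu(\partial_\epsilon E)=O(\epsilon/\delta)\nu(E)$, and proposition \ref{pro:FN} gives $\nu(E)$.
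\end{proof}

\begin{proof}[Proof of theorem \ref{thm:subgroups}]
By lemmas \ref{lem:unfold} and \ref{lem:partition},
$$\sum_{[H]:\ \ell(H)\le L}\frac1{[\hat H:H]}=\sum_{Y\in\sY}\int_{\{\len-\ex\le L\}}\chi\,d\Lambda_Y.$$
Apply proposition \ref{pro:count} with $f=\hat\chi$ and $\beta=\widehat\ex$, and then lemma \ref{lem:constant}. This proves the theorem, in every rank, for the weighted count on the left.

It remains to bound the number of classes with $j=[\hat H:H]\ge2$. The group $\hat H$ is torsion-free and virtually free, so it is free by [Stallings, 1968]. It is Schottky, of rank $r'=1+(r-1)/j$, and $2\le r'<r$. A carrier of $\hat H$ of excess at most $1$ is uniformly straight. Its $j$-fold cover corresponding to $H$ has the same developing map, so it is a uniformly straight carrier of $H$. By lemmas \ref{lem:straight} and \ref{lem:transition}, $\ell(H)\ge j\,\ell(\hat H)-C$. Hence $\ell(\hat H)\le L/2+C$.

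In rank $r'$ all weights are at least $1/r$. So by the weighted count there are $O(L^{3r}e^{hL/2})$ possible classes $[\hat H]$. Each has boundedly many subgroups of index $j<r$. This contribution is absorbed by the error term.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:surfaces}]
On $\sL_Y$ let $f$ be $\chi$ times the indicator of the condition that the core is homeomorphic to $S$. On $\sL_Y\cap\{\chi>0\}$ let $\beta=\len-\ell_\partial/2$. Both functions are Lipschitz, by corollary \ref{cor:lip} and lemmas \ref{lem:straight} and \ref{lem:boundary}. Extend them to $\bG^\sE$ and apply proposition \ref{pro:count} with $L/2$ in place of $L$. As in the previous proof, this gives an expansion of the required form for the weighted count. Since $\ell_\partial=2\ell+O(1)$, the weights can be removed as before.

To find the leading coefficient, let $g^i$ be a sequence as in lemma \ref{lem:limit}. For large $i$, the three branches of the developed tree at a vertex have their limit points in three disjoint arcs, ordered like $\xi_v$. A positively oriented side of the convex hull that joins two of these arcs goes from one to the next. So the boundary loops are those of the ribbon structure defined by the cyclic orders of the $\xi_v$, and the core is homeomorphic to its thickening.

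The quantity $\ell-\ell_\partial/2$ depends only on the holonomy. To find its limit we may therefore move each vertex to the center $p(\xi_v)$. Then the excess tends to $0$ and all angles tend to $2\pi/3$. The boundary loops have $6r-6$ corners in total. Each corner shortens its loop by $-2\log\sin(\pi/3)+o(1)=\log(4/3)+o(1)$. Hence
$$\beta(\bg^i)\to\sum_v\ex(\xi_v)+(3r-3)\log(4/3).$$
By lemma \ref{lem:constant}, each ribbon structure on $Y$ with thickening $S$ contributes
$$\frac1{|\Aut Y|}\left(\frac{27}{8\vol(T_1M)}\cdot\frac14\cdot\frac{64}{27}\right)^{r-1}=\frac1{|\Aut Y|}\left(\frac2{\vol(T_1M)}\right)^{r-1}$$
to the coefficient of $(L/2)^{3r-4}e^{L/2}/(3r-4)!$. By the orbit-stabilizer formula, the sum of $|\Aut Y|^{-1}$ over all $Y$ and all such structures is $\mathfrak m_S$.
\end{proof}

\section*{References}
{\small
\begin{description}\itemsep0pt
\item[{[Bowen, 2007]}] L. Bowen, A generalization of the prime geodesic theorem to counting conjugacy classes of free subgroups, Geom. Dedicata 124; arXiv:math/0606162.
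\item[{[Calegari and Gabai, 2006]}] D. Calegari and D. Gabai, Shrinkwrapping and the taming of hyperbolic 3-manifolds, J. Amer. Math. Soc. 19.
\item[{[Canary, 1996]}] R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, Topology 35.
\item[{[Chakraborty, Choi and Nag, 2026]}] R. Chakraborty, I. Choi and B. Nag, Counting elements and conjugacy classes of fixed genus in hyperbolic groups, arXiv:2611.25330.
\item[{[Coornaert, Delzant and Papadopoulos, 1990]}] M. Coornaert, T. Delzant and A. Papadopoulos, G\'eom\'etrie et th\'eorie des groupes, Lecture Notes in Math. 1441.
\item[{[Erlandsson and Souto, 2023]}] V. Erlandsson and J. Souto, Counting geodesics of given commutator length, arXiv:2304.10274.
\item[{[Heusener and Porti, 2018]}] M. Heusener and J. Porti, Holomorphic volume forms on representation varieties of surfaces with boundary, arXiv:1804.07504.
\item[{[Huber, 1959]}] H. Huber, Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen, Math. Ann. 138.
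\item[{[Kapovich and Weidmann, 2003]}] I. Kapovich and R. Weidmann, Nielsen methods and groups acting on hyperbolic spaces, Geom. Dedicata 98.
\item[{[Kleinbock and Margulis, 1996]}] D. Kleinbock and G. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces, Amer. Math. Soc. Transl. Ser. 2, 171.
\item[{[Kohav and Lazarovich, 2024]}] J. Kohav and N. Lazarovich, Ascending chains of free quasiconvex subgroups, arXiv:2405.13534.
\item[{[Lazarovich and Munro, 2026]}] N. Lazarovich and Z. Munro, On intersections of locally quasiconvex subgroups, arXiv:2608.15747.
\item[{[Margulis, 2004]}] G. Margulis, On some aspects of the theory of Anosov systems, Springer.
\item[{[Moore, 1987]}] C. Moore, Exponential decay of correlation coefficients for geodesic flows, MSRI Publ. 6.
\item[{[Souto, 2008]}] J. Souto, The rank of the fundamental group of certain hyperbolic 3-manifolds fibering over the circle, Geom. Topol. Monogr. 14.
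\item[{[Stallings, 1968]}] J. Stallings, On torsion-free groups with infinitely many ends, Ann. of Math. 88.
\item[{[Wolpert, 1985]}] S. Wolpert, On the Weil-Petersson geometry of the moduli space of curves, Amer. J. Math. 107.
\item[{[Wright, 2025]}] S. Wright, Random covers of surfaces, arXiv:2511.22731.
\end{description}}

\end{document}
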